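\documentclass{amsart}
\usepackage{amssymb,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Global regularity for Maxwell's equations]{Global regularity for
three-dimensional Maxwell's equations with cubic conductivity or passive
cubic memory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Maxwell's equations in $\R^3$ with the nonlinear Ohm's law
$J=|E|^2E$ have global smooth solutions for smooth data of any size, with no
symmetry assumption. Linear dispersion of Debye, Drude or Lorentz type is
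allowed. The divergence-free part of the electric field is controlled by
dispersive estimates. The gradient part does not disperse, and we control it
by a weighted elliptic inequality which gives a Morrey estimate for the charge
density. We deduce global regularity for the passive retarded cubic law of
Debye type, which answers a question of R.~He.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $E,H\colon[0,T)\times\R^3\to\R^3$ be the electric and magnetic fields in a
homogeneous isotropic medium whose conductivity is proportional to the
intensity $|E|^2$. In suitable units, they solve
\begin{equation}\label{eq:maxwell}
\partial_tE=\curl H-g(E),\qquad \partial_tH=-\curl E,\qquad
\text{where } g(a)=|a|^2a .
\end{equation}
Linear conduction and dispersion can be described by auxiliary fields obeying
ordinary differential equations at each point. To include them, we fix
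$n\ge2$ and a real $n\times n$ matrix $\ell$, and consider
$U=(U_1,\dots,U_n)$, where each $U_j$ takes values in $\R^3$, $U_1=E$ and
$U_2=H$. We study the Cauchy problem
\begin{equation}\label{eq:system}
\partial_tU=\M U+LU-(g(E),0,\dots,0),\qquad U(0)=U^0,
\end{equation}
where $\M U=(\curl H,-\curl E,0,\dots,0)$ and $(LU)_j=\sum_k\ell_{jk}U_k$.
There is no sign condition on $\ell$ and no divergence condition on $U^0$.
System \eqref{eq:maxwell} is the case $n=2$, $\ell=0$.

We write $\|\cdot\|_r$ for the norm of $L^r(\R^3)$, $H^s$ for $H^s(\R^3)$,
$\Lambda=(-\Delta)^{1/2}$ and $\delta_hf=f(\cdot+h)-f$. Matrices carry the
Euclidean norm. The projection onto divergence-free fields is $\PP$; it is
bounded on $L^r$ for $1<r<\infty$. The Helmholtz decomposition of $E$ is
\[
E=E^\perp+E^\parallel,\qquad E^\perp=\PP E,\qquad
E^\parallel=\nabla\Delta^{-1}\dv E .
\]

Since $g$ is monotone, the method of Lions and Strauss \cite{LS} gives global
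solutions of \eqref{eq:maxwell} in $L^2$ and in $H^1$. Weak solutions for
monotone Ohm's laws were studied by Yin \cite{Yin99} and by Griepentrog and
Naumann \cite{GN}, and a related stochastic problem by Hornung \cite{Hor}.
Monotonicity is lost after two differentiations, so it does not show that
smooth solutions stay smooth. For quasilinear systems with conductivity,
global smooth solutions were obtained for small data in \cite{LPS}. For the
scalar analogue $v_{tt}-\Delta v+v_t^3=0$ in $\R^3$, Todorova, U\u{g}urlu and
Yordanov \cite{TUY} proved global regularity for radial data, and Wakasa and
Yordanov \cite{WY} extended this to higher powers.

Maxwell's equations present two difficulties. First, the $H^1$ bound is
critical for the scaling $E\mapsto\lambda^{1/2}E(\lambda t,\lambda x)$. The
second has no scalar counterpart: the field $E^\parallel=\nabla\phi$ does not
propagate. If $E^\perp$ is neglected, it solves
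\begin{equation}\label{eq:static}
\Delta\partial_t\phi+\dv\bigl(|\nabla\phi|^2\nabla\phi\bigr)=0 .
\end{equation}
This equation has no smoothing effect. It is invariant under
$E\mapsto E(t,\lambda x)$, and for this scaling the $H^1$ bound is
supercritical. Our main result is that singularities nevertheless do not form.

\begin{thm}\label{thm:main}
Let $m\ge2$ be an integer and $U^0\in H^m$. Then \eqref{eq:system} has a
unique global solution
\[
U\in C([0,\infty);H^m)\cap C^1([0,\infty);H^{m-1}).
\]
If instead $U^0\in C^\infty(\R^3)$, with no condition at infinity, then
\eqref{eq:system} has a unique solution in $C^\infty([0,\infty)\times\R^3)$.
\end{thm}

The second difficulty is resolved by the following elliptic inequality. What
matters is that it allows $\alpha>1$, the range in which a bound on
$\int|x-x_0|^{-\alpha}|\dv E|^2\,dx$ controls $E^\parallel(x_0)$.

\begin{thm}\label{thm:weighted}
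Let $0<\alpha\le4/3$. For every $E\in H^2(\R^3;\R^3)$,
\[
\int_{\R^3}\frac{\dv E\,\dv g(E)}{|x|^\alpha}\,dx\ge
\frac16\int_{\R^3}\frac{|E|^2|\nabla E|^2}{|x|^\alpha}\,dx
-27\int_{\R^3}\frac{|E|^2|\curl E|^2}{|x|^\alpha}\,dx .
\]
\end{thm}

Theorem~\ref{thm:main} also applies to media with memory. For retarded cubic
laws, local and small data results are given in \cite{BS,DIW}. Recently He
\cite{He} considered the law
\begin{equation}\label{eq:He}
\cD=\cE\pm\kappa|Y|^2Y,\qquad \partial_tY=\gamma(\cE-Y),\qquad\kappa,\gamma>0,
\end{equation}
between the displacement $\cD$ and the electric field $\cE$. For the active
sign $-$, that paper constructs smooth finite energy solutions which blow up.
For the passive sign $+$, it proves global well-posedness for transverse
fields depending on one space variable, and leaves open whether singular
solutions exist in two or three dimensions \cite[\S1.4 and Remark~6.12]{He}.
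We show in \S\ref{sec:retarded} that the passive law has global smooth
solutions in both cases.

Several ingredients of the proof have precedents. Separating $E^\perp$ from
$E^\parallel$ and applying Strichartz estimates to the former is the strategy
of Joly, M\'etivier and Rauch \cite{JMR} for ferromagnetic media. In the time
harmonic setting, Yin \cite{Yin04} and Alberti and Capdeboscq \cite{AC} bound
the gradient part of a Helmholtz decomposition by Campanato estimates for a
scalar elliptic equation. Estimates for second derivatives with weight
$|x-x_0|^{-\alpha}$ go back to Cordes \cite{Cor} and Koshelev \cite{Kos}, and
the null Lagrangian in \S\ref{sec:weighted} is a standard tool for the
$p$-Laplacian; see, for example, \cite{HS}. Lemma~\ref{lem:root} is related to
the estimates for square roots of Lions and Villani \cite{LV}. The passage from
local smoothing to Strichartz estimates follows Rodnianski and Schlag
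\cite{RS}.

We treat only the whole space, constant isotropic coefficients and the cubic
power, and we obtain no bounds that are uniform in time. The Kerr--Debye and
instantaneous Kerr laws are not of the form \eqref{eq:system} and are not
covered.

In Section~\ref{sec:main} we derive Theorem~\ref{thm:main} from four a priori
estimates and prove three of them. Section~\ref{sec:retarded} states the
result for retarded materials, whose proof is in the appendix.
Section~\ref{sec:weighted} contains the proof of Theorem~\ref{thm:weighted}
and of the fourth estimate.

\section{$H^m$ regularity for $E$ and $H$}\label{sec:main}

The plan is to show that $E^\perp\in L^2_tL^\infty_x$ and
$E^\parallel\in L^\infty_{t,x}$. By the following standard lemma, this is
enough.

\begin{lem}\label{lem:local}
For $m\ge2$ and $U^0\in H^m$, problem \eqref{eq:system} has a unique maximal
solution $U\in C([0,T);H^m)\cap C^1([0,T);H^{m-1})$. If $T<\infty$, then
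$\int_0^T\|E\|_\infty^2\,dt=\infty$.
\end{lem}

\begin{proof}
The group $e^{t\M}$ is unitary on $H^m$, and $H^m$ is an algebra. Picard
iteration gives a unique solution, which continues while its $H^m$ norm is
bounded. The criterion follows from Moser's inequality
$\|g(E)\|_{H^m}\le C\|E\|_\infty^2\|E\|_{H^m}$ and Gronwall's lemma.
\end{proof}

From now on $T$ is finite and $U\in C([0,T);H^2)$ solves \eqref{eq:system}.
Constants $C$ may depend on $T$, $\ell$, $U^0$ and fixed exponents. They never
depend on the subinterval of $[0,T)$ under consideration.

We shall express the dissipation through the quadratic map
\[
\Phi(a)=\Bigl(\tfrac1{\sqrt2}\,a\otimes a,\ \tfrac12|a|^2\Bigr)\in\R^{10},
\qquad a\in\R^3 .
\]
Expanding in terms of $|a|^2$, $|b|^2$ and $a\cdot b$, one checks that
\begin{align}
(a-b)\cdot(g(a)-g(b))&=|\Phi(a)-\Phi(b)|^2+\tfrac14|a-b|^4,\label{eq:id1}\\
v\cdot Dg(a)v&=|D\Phi(a)v|^2=|a|^2|v|^2+2(a\cdot v)^2.\label{eq:id2}
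\end{align}
We abbreviate $\Phi=\Phi(E)$ and $g=g(E)$. The first estimate says that the
equation is still dissipative slightly above $H^1$.

\begin{prop}\label{prop:frac}
There is an absolute constant $\sigma\in(0,1/4]$ such that, with $s=1+\sigma$,
\[
\sup_{t<T}\|U(t)\|_{H^s}^2+\int_0^T\|\Phi\|_{H^s}^2\,dt\le C .
\]
\end{prop}

We fix this $\sigma$ and set $p=6/(3-2\sigma)\in(2,12/5]$. Then
$H^\sigma\subset L^p$, $H^s\subset L^{6/(1-2\sigma)}$ and
$3p\le6/(1-2\sigma)$. Proposition~\ref{prop:frac} and the equation therefore
give, for $t<T$,
\begin{equation}\label{eq:b1}
\|U\|_{L^2\cap L^{3p}}+\|\nabla U\|_{L^2\cap L^p}
+\|\partial_tU\|_{L^2\cap L^p}\le C .
\end{equation}
Since $|E|^2\le2|\Phi|$ and $\|E\|_8^8\le\|E\|_6^4\|E\|_{12}^4$, they also give
\begin{equation}\label{eq:b2}
\int_0^T\Bigl(\|E\|_4^4+\|E\|_{12/(1-2\sigma)}^4+\|E\|_8^8\Bigr)\,dt\le C .
\end{equation}

\begin{prop}\label{prop:perp}
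We have $\int_0^T\|E^\perp\|_\infty^2\,dt\le C$.
\end{prop}

The last two estimates involve, for $t_1<T$, the quantities
\[
X=\int_0^{t_1}\Bigl(\|\curl E\|_4^4+\|\partial_tE^\perp\|_4^4\Bigr)\,dt,
\qquad Z=\int_0^{t_1}\|\partial_tE\|_4^4\,dt .
\]
Both are finite, because $\nabla U$ and $\partial_tU$ belong to
$C([0,T);H^1)$.

\begin{prop}\label{prop:XZ}
There is $\nu<1$, independent of $t_1$, such that $X\le C(1+Z)^\nu$.
\end{prop}

\begin{prop}\label{prop:par}
We have $\sup_{t\le t_1}\|E^\parallel(t)\|_\infty^4\le C(1+X)$.
\end{prop}

Assuming these four propositions, we prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the maximal time $T$ in Lemma~\ref{lem:local} is finite. From
$\partial_tE^\parallel=(1-\PP)((LU)_1-g)$ and \eqref{eq:b1} we obtain
\[
Z\le C\Bigl(1+X+\int_0^{t_1}\|E\|_{12}^{12}\,dt\Bigr).
\]
The Gagliardo--Nirenberg inequality and \eqref{eq:b1} give
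\[
\|E^\perp\|_{12}^{12}\le C\|E^\perp\|_6^8\|\nabla E^\perp\|_4^4
\le C\|\curl E\|_4^4 .
\]
By Proposition~\ref{prop:par} and \eqref{eq:b2},
\[
\int_0^{t_1}\|E^\parallel\|_{12}^{12}\,dt\le
\sup_{t\le t_1}\|E^\parallel\|_\infty^4\int_0^{t_1}\|E^\parallel\|_8^8\,dt
\le C(1+X).
\]
Hence $Z\le C(1+X)\le C(1+Z)^\nu$ by Proposition~\ref{prop:XZ}. As $\nu<1$,
both $Z$ and $X$ are bounded independently of $t_1$. By
Proposition~\ref{prop:par}, $E^\parallel$ is bounded on $[0,T)\times\R^3$.
Together with Proposition~\ref{prop:perp}, this gives
$\int_0^T\|E\|_\infty^2\,dt<\infty$, which contradicts Lemma~\ref{lem:local}.

In particular, data in $C_c^\infty$ give global smooth solutions. By the local
energy inequality, two $C^1$ solutions whose data agree for $|x|\le R$ agree
for $|x|+t\le R$. For general smooth data, we cut off $U^0$ outside larger and
larger balls and glue the resulting solutions.
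\end{proof}

The proof of Proposition~\ref{prop:frac} rests on a one-dimensional lemma.

\begin{lem}\label{lem:root}
Let $0<\sigma\le1/4$, $s=1+\sigma$, $f\in H^2(\R;\R^3)$ and $Q=f\otimes f$.
Then, with an absolute constant $C_0$,
\[
\int_0^\infty\|\delta_hf\|_{L^4(\R)}^4\,\frac{dh}{h^{1+2s}}
\le C_0\,\sigma^{-1/2}\,\bigl\||\partial|^sQ\bigr\|_{L^2(\R)}^2 .
\]
\end{lem}

\begin{proof}
In this proof all constants are absolute, and $\|\cdot\|$ is the norm of
$L^2(\R)$. Set
\begin{align*}
\omega(x,h)&=\max_{|y|\le h}|f(x+y)-f(x)|,\\
e(x,h)&=\min_{M\in\R^{3\times3}}\ \max_{|y|\le h}|Q(x+y)-Q(x)-yM| .
\end{align*}

\emph{Step 1. Decay of the oscillation.} We claim that for $0<\theta\le1$,
\begin{equation}\label{eq:decay}
\omega(x,\theta h)\le C\bigl(\theta\,\omega(x,h)+e(x,h)^{1/2}\bigr).
\end{equation}
Write $b=|f(x)|$, $\omega=\omega(x,h)$ and $e=e(x,h)$, and let $M$ attain the
minimum. For $|y|\le h$ we have $|Q(x+y)+Q(x-y)-2Q(x)|\le2e$. Taking the trace
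gives $|f(x+y)|^2\le2b^2+4e$. If $b^2\le e$, then $\omega\le Ce^{1/2}$ and
\eqref{eq:decay} follows.

Suppose that $b^2>e$. Then $|f(x+y)|\le3b$ for $|y|\le h$. Hence
$\omega\le4b$ and $h|M|\le4b\omega+e$, so that
\[
|Q(x+y)-Q(x)|\le4\theta b\omega+2e\qquad\text{for }|y|\le\theta h .
\]
By continuity, there is such a $y$ with
$|f(x+y)-f(x)|=\frac14\omega(x,\theta h)\le b$. For this $y$ we have
$|f(x+y)+f(x)|\ge b$. Since
$\sqrt2\,|u\otimes u-v\otimes v|\ge|u-v|\,|u+v|$, we obtain
\[
\tfrac14\,b\,\omega(x,\theta h)\le\sqrt2\,(4\theta b\omega+2e).
\]
As $e/b\le e^{1/2}$, this proves \eqref{eq:decay}.

\emph{Step 2. Absorption.} Let
$\Omega=\int_0^\infty\int_\R\omega^4\,dx\,h^{-1-2s}dh$. This is finite, since
$\int\omega^4dx$ is $O(h^4)$ for $h\le1$ and $O(h)$ for $h\ge1$. By
\eqref{eq:decay} and a change of variable,
\[
\theta^{2s}\Omega\le C\theta^4\Omega
+C\int_0^\infty\!\!\int_\R e^2\,dx\,\frac{dh}{h^{1+2s}} .
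\]
As $2s\le5/2$, a small absolute $\theta$ lets us absorb the first term on the
right. Since $|\delta_hf(x)|\le\omega(x,h)$, it remains to bound the last
integral.

\emph{Step 3. Affine approximation.} Write $Q=Q_1+Q_2$, where $Q_1$ contains
the frequencies $|\xi|\le1/h$. Take $M=Q_1'(x)$ and $J=[x-h,x+h]$. Then
\[
e\le h\int_J|Q_1''|+2\max_J|Q_2|,\qquad
\max_J|Q_2|^2\le\fint_J|Q_2|^2+2\int_J|Q_2||Q_2'| .
\]
Consequently
\[
\int_\R e^2\,dx\le C\bigl(h^4\|Q_1''\|^2+\|Q_2\|^2+h\|Q_2\|\,\|Q_2'\|\bigr).
\]
By Plancherel's theorem, the integrals of $h^4\|Q_1''\|^2$, $\|Q_2\|^2$ and
$h^2\|Q_2'\|^2$ against $h^{-1-2s}dh$ are equal to $\||\partial|^sQ\|^2$
multiplied by $\frac1{4-2s}$, $\frac1{2s}$ and $\frac1{2\sigma}$ respectively.
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frac}]
For $0<\sigma\le1/4$ and $\xi\in\R$, scaling shows that
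\[
|\xi|^{2s}=c_\sigma\int_0^\infty\Bigl(\xi^2-\frac{2-2\cos h\xi}{h^2}\Bigr)
\frac{dh}{h^{1+2\sigma}} .
\]
The integrand is nonnegative. Taking $\xi=1$ and keeping only $h\ge4$, we find
$0<c_\sigma\le6\sigma$. Let $f\in H^2(\R;\R^3)$. By Plancherel's theorem,
\eqref{eq:id1} and \eqref{eq:id2},
\begin{align*}
\int_\R|\partial|^sf\cdot|\partial|^sg(f)\,dx
&=c_\sigma\int_0^\infty\!\!\int_\R\Bigl(f'\cdot g(f)'
-\frac{\delta_hf\cdot\delta_hg(f)}{h^2}\Bigr)dx\,\frac{dh}{h^{1+2\sigma}}\\
&=\bigl\||\partial|^s\Phi(f)\bigr\|_{L^2(\R)}^2
-\frac{c_\sigma}4\int_0^\infty\|\delta_hf\|_{L^4(\R)}^4\,\frac{dh}{h^{1+2s}} .
\end{align*}
By Lemma~\ref{lem:root}, this is at least
$(1-3C_0\sigma^{1/2})\||\partial|^s\Phi(f)\|_{L^2(\R)}^2$. We fix $\sigma$ so
that $3C_0\sigma^{1/2}\le1/2$.

Equip $H^s$ with the equivalent Hilbert norm given by
$\|v\|_*^2=\|v\|_2^2+\sum_{k=1}^3\||\partial_k|^sv\|_2^2$. The group $e^{t\M}$
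is unitary for this norm. We apply the inequality above to $E(t)$ on almost
every line parallel to a coordinate axis, and use $E\cdot g\ge|\Phi|^2$. This
gives
\[
\frac{d}{dt}\|U\|_*^2+\|\Phi\|_*^2\le C\|U\|_*^2,
\]
and Gronwall's lemma concludes the proof.
\end{proof}

We turn to the dispersive estimates. Let $\Pi U=(\PP U_1,\PP U_2,0,\dots,0)$.
Then $e^{t\M}\Pi=e^{it\Lambda}\Pi_++e^{-it\Lambda}\Pi_-$, where $\Pi_\pm$ are
Fourier multipliers bounded on $L^2$. Fix $r$ and $q$ such that
\begin{equation}\label{eq:qr}
6<r<\infty,\qquad \frac1q+\frac3r=\frac12,\qquad\text{so that }q>2 .
\end{equation}
We use two known results. The first is the Strichartz estimate \cite{GV}
\[
\|\Lambda^{-1}e^{\pm it\Lambda}u\|_{L^q(\R;L^r)}\le C\|u\|_2 .
\]
The second is the Christ--Kiselev lemma \cite{CK}. Let $I$ be an interval and
$B_1,B_2$ Banach spaces. If $F\mapsto\int_I\mathcal K(t,\tau)F(\tau)\,d\tau$
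is bounded from $L^2(I;B_1)$ to $L^q(I;B_2)$ with $q>2$, then so is the
operator obtained by integrating only over $\tau<t$, and its norm is larger
by at most a factor depending on $q$.

\begin{lem}\label{lem:str}
Let $I=[t_0,t_1]\subset[0,T)$ and $h\in\R^3$. Set
\[
a(t,x)=1+|E(t,x)|+|E(t,x+h)|,\qquad K=\|E^\perp\|_{L^2(I;L^\infty)} .
\]
If $V\in C(I;L^2)$ solves $\partial_tV=\M V+F$, then
\[
\|\Lambda^{-1}\Pi V\|_{L^q(I;L^r)}\le
C\Bigl(\|V(t_0)\|_2+(1+K)\|F/a\|_{L^2(I\times\R^3)}\Bigr),
\]
with $C$ independent of $I$ and $h$.
\end{lem}

\begin{proof}
\emph{Step 1. A time-independent majorant of $E^\parallel$.} The charge
$\rho=\dv E$ satisfies $\partial_t\rho=-\dv g+\dv(LU)_1$. By \eqref{eq:id2},
$|\rho\dv g|\le C|E|^2|\nabla E|^2\le C|\nabla\Phi|^2$. Hence, for almost
every $x$,
\[
\partial_t\rho^2\le C|\nabla\Phi|^2+C|\rho|\,|\nabla U| .
\]
Integrating in time gives $\sup_{t<T}|\rho(t,x)|\le CG(x)$, where
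\[
G=|\rho(0)|+\Bigl(\int_0^T|\nabla\Phi|^2\,dt\Bigr)^{1/2}
+\int_0^T|\nabla U|\,dt .
\]
By Minkowski's inequality and Proposition~\ref{prop:frac},
$G\in L^2\cap L^p$. Thus
\[
|E^\parallel(t,x)|\le CW(x),\qquad W(x)=\int_{\R^3}\frac{G(y)}{|x-y|^2}\,dy .
\]

\emph{Step 2. Local smoothing.} Let $v=e^{\pm it\Lambda}u$ with $\|u\|_2=1$.
We claim that
\begin{equation}\label{eq:smooth}
\|Wv\|_{L^2((0,T)\times\R^3)}\le C .
\end{equation}
We first recall the local energy estimate
\begin{equation}\label{eq:LE}
\int_\R\int_{B(y,R)}|v|^2\,dx\,dt\le CR\qquad(y\in\R^3,\ R>0).
\end{equation}
To see it, split $\hat u$ into six pieces supported in the cones
$\pm\xi_k\ge|\xi|/\sqrt3$. On each cone, $\xi_k$ can be replaced by $|\xi|$ as
a coordinate, with Jacobian at least $1/\sqrt3$. Plancherel's theorem bounds
the $L^2$ norm of the corresponding wave on every hyperplane
$\{x_k=\text{const}\}$ of space-time. Integration in $x_k$ gives
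\eqref{eq:LE}.

Next, $W\le C\|G\|_2+C\sum_RW_R$, where $R$ runs over $1,\frac12,\frac14,\dots$
and $W_R(x)=R\fint_{B(x,R)}G$. Set
$\mu_R(y)=\int_0^T\fint_{B(y,R)}|v|^2\,dx\,dt$. Then $\|\mu_R\|_1=T$, and
$\|\mu_R\|_\infty\le CR^{-2}$ by \eqref{eq:LE}. The inequalities of Jensen and
H\"older give
\[
\int_0^T\!\!\int W_R^2|v|^2\le R^2\int G^2\mu_R
\le R^2\|G\|_p^2\|\mu_R\|_1^{1-2/p}\|\mu_R\|_\infty^{2/p}\le CR^{2-4/p}.
\]
Since $p>2$, the square roots of these bounds are summable, and
\eqref{eq:smooth} follows. The same bound holds for every translate of $W$.

\emph{Step 3. Duality.} We have
$a\le1+2\|E^\perp(t)\|_\infty+CW+CW(\cdot+h)$. By Step~2,
\[
\|a\,e^{t\M}\Pi u\|_{L^2(I\times\R^3)}\le C(1+K)\|u\|_2 .
\]
The dual estimate is
\[
\Bigl\|\int_Ie^{-\tau\M}\Pi F(\tau)\,d\tau\Bigr\|_2
\le C(1+K)\|F/a\|_{L^2(I\times\R^3)} .
\]
Compose it with the Strichartz estimate and apply the Christ--Kiselev lemma.
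This bounds the integral in Duhamel's formula for $\Pi V$, and the Strichartz
estimate bounds the remaining term.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perp}]
Let $\theta=1-2/p=2\sigma/3$ and choose $r>3/\theta$ in \eqref{eq:qr}. For
$|h|\le2$ and $k=1,2,3$, we apply Lemma~\ref{lem:str} to
$V=\delta_h\partial_kU$. Its source is
$F=LV-(\delta_h\partial_kg,0,\dots,0)$. The identity
\[
\partial_kg=\bigl(\partial_k(E\otimes E)\bigr)E+\tfrac12(\partial_k|E|^2)E
\]
shows that $\partial_kg$ is bilinear in $E$ and $\partial_k\Phi$. Since
$|\delta_hE|\le a|\delta_hE|^\theta$, it follows that
\[
|F|/a\le C\bigl(|V|+|\delta_h\nabla\Phi|
+|\delta_hE|^\theta|\nabla\Phi|\bigr).
\]
By Proposition~\ref{prop:frac} and H\"older's inequality,
\begin{gather*}
\|V\|_2\le C|h|^\sigma,\qquad
\|\delta_h\nabla\Phi\|_2\le C|h|^\sigma\|\Phi\|_{H^s},\\
\bigl\||\delta_hE|^\theta\nabla\Phi\bigr\|_2
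\le\|\delta_hE\|_2^\theta\|\nabla\Phi\|_p\le C|h|^\theta\|\Phi\|_{H^s} .
\end{gather*}
Set $d=(T-t_0)^{1/2}+\|\Phi\|_{L^2(t_0,T;H^s)}$. Lemma~\ref{lem:str} and the
boundedness of the Riesz transforms on $L^r$ give
\[
\|\delta_hE^\perp\|_{L^q(I;L^r)}\le C|h|^\theta\bigl(1+(1+K)d\bigr).
\]
Comparing the averages of a continuous function $f$ on concentric dyadic
balls, we have
\[
\|f\|_\infty\le C\|f\|_2
+C\sum_{j\ge0}2^{3j/r}\fint_{|h|\le2^{1-j}}\|\delta_hf\|_r\,dh .
\]
We apply this to $E^\perp(t)$ and take the norm in $L^2(I)$. Since $q>2$ and
$3/r<\theta$, we obtain $K\le C+C(1+K)d$, with $C$ independent of $t_0$ and
$t_1$. By Proposition~\ref{prop:frac}, $d\to0$ as $t_0\to T$. Fix $t_0$ such
that $Cd\le1/2$. As $K$ is finite, it is bounded independently of $t_1<T$. On
$[0,t_0]$, the field $E^\perp$ is bounded in $H^2\subset L^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:XZ}]
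We work on $I=[0,t_1]$ and denote time derivatives by subscripts.

\emph{Step 1. Second time derivatives.} The field $V=U_{tt}\in C(I;L^2)$
solves $\partial_tV=\M V+F$ with $F=LV-(g_{tt},0,\dots,0)\in C(I;L^2)$. Here
\[
g_{tt}=Dg(E)E_{tt}+D^2g(E)(E_t,E_t),\qquad
|D^2g(E)(E_t,E_t)|\le6|E||E_t|^2 .
\]
The energy identity and \eqref{eq:id2} give
\[
\frac12\frac{d}{dt}\|V\|_2^2+\bigl\||E|E_{tt}\bigr\|_2^2
\le C\|V\|_2^2+6\bigl\||E|E_{tt}\bigr\|_2\|E_t\|_4^2 .
\]
Hence $\sup_I\|V\|_2^2+\int_I\||E|E_{tt}\|_2^2\,dt\le C(1+Z)$. Moreover
\[
|F|\le C(1+|E|)\bigl(|V|+|E||E_{tt}|+|E_t|^2\bigr).
\]
Lemma~\ref{lem:str} with $h=0$ and Proposition~\ref{prop:perp} now give, for
each pair $(q,r)$ as in \eqref{eq:qr},
\[
\|\Lambda^{-1}\Pi U_{tt}\|_{L^q(I;L^r)}\le C(1+Z)^{1/2}.
\]
Let $\cS=\curl(1-\Delta)^{-1}$. We have $\cS=\cS\PP$, and $\cS\Lambda$ is
bounded on $L^r$ by Mikhlin's theorem. Therefore
\begin{equation}\label{eq:high}
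\|\cS E_{tt}\|_{L^q(I;L^r)}+\|\cS H_{tt}\|_{L^q(I;L^r)}\le C(1+Z)^{1/2}.
\end{equation}

\emph{Step 2. Recovering first derivatives.} For every field $u$ we have
$\PP u=\cS\curl u+(1-\Delta)^{-1}\PP u$. We apply this to $E_t$ and $H_t$, and
compute their curls from the time derivative of \eqref{eq:system}. This gives
\begin{equation}\label{eq:recover}
\PP E_t=-\cS H_{tt}+R_1,\qquad \PP H_t=\cS E_{tt}+\cS g_t+R_2,
\end{equation}
where $\|R_1\|_{H^1}+\|R_2\|_{H^1}\le C\|U_t\|_2\le C$. By Sobolev's inequality
and \eqref{eq:b1},
\[
\|\cS g_t\|_p\le C\|g_t\|_{3p/(3+p)}\le C\|E\|_6^2\|E_t\|_p\le C .
\]
So \eqref{eq:recover} and \eqref{eq:b1} show that $\cS E_{tt}$ and
$\cS H_{tt}$ are bounded in $L^\infty(I;L^p)$.

\emph{Step 3. Interpolation.} Define $\beta$ by
$\frac14=\frac{1-\beta}p+\frac\beta r$. As $r\to\infty$, $\beta$ tends to
$1-p/4<1/2$. Fix $r$ so large that $\beta<1/2$. Then $4\beta<q$, and we can
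interpolate the last bound with \eqref{eq:high} to get
\[
\int_I\bigl(\|\cS E_{tt}\|_4^4+\|\cS H_{tt}\|_4^4\bigr)\,dt
\le C(1+Z)^{2\beta}.
\]
Next, define $\tilde p$ by $\frac1{\tilde p}=\frac7{12}-\frac2{3p}$. Since
$2<p\le12/5$, we have $3<\tilde p<4$. Interpolating $L^{\tilde p}$ between
$L^2$ and $L^4$, we find $\beta'<1$ such that
\[
\|\cS g_t\|_4\le C\|g_t\|_{12/7}\le C\|E\|_{3p}^2\|E_t\|_{\tilde p}
\le C\|E_t\|_4^{\beta'} .
\]
Thus $\int_I\|\cS g_t\|_4^4\,dt\le CZ^{\beta'}$. Finally,
$\curl E=-\PP H_t+\PP(LU)_2$ and $\|U\|_4\le C$. The proposition follows from
\eqref{eq:recover}, with $\nu=\max(2\beta,\beta')$.
\end{proof}

\section{Retarded materials}\label{sec:retarded}

We now consider Maxwell's equations
\begin{equation}\label{eq:ret1}
\partial_t\cD=\curl\cH,\qquad\partial_t\cH=-\curl\cE,\qquad
(\cE,\cH)(0)=(\cE_0,\cH_0),
\end{equation}
with the passive law \eqref{eq:He}, to which we add a linear response:
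\begin{equation}\label{eq:ret2}
\begin{gathered}
\cD(t)=\cE(t)+\int_0^t\chi(t-\tau)\cE(\tau)\,d\tau+\kappa|Y(t)|^2Y(t),\\
Y(t)=\gamma\int_0^te^{-\gamma(t-\tau)}\cE(\tau)\,d\tau .
\end{gathered}
\end{equation}
This is the Cauchy problem with zero history of \cite{He} for the kernel
denoted there by $\chi^{(3)}_{+1}$, in units where $\varepsilon_0=\mu_0=1$.
We assume that
\begin{equation}\label{eq:chi}
\chi(\tau)=c\cdot e^{\tau A}b\qquad\text{for some }d\ge1,\ A\in\R^{d\times d}
\text{ and }b,c\in\R^d .
\end{equation}
This includes $\chi=0$ and every finite sum of Debye, Drude and Lorentz
kernels. The evolution preserves $\dv\cD$ and $\dv\cH$, so these vanish
whenever the data are divergence free.

\begin{thm}\label{thm:retarded}
Let $\kappa,\gamma>0$ and assume \eqref{eq:chi}. For every integer $m\ge2$ and
all $\cE_0,\cH_0\in H^m$, problem \eqref{eq:ret1}--\eqref{eq:ret2} has a
unique global solution
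\[
(\cE,\cH)\in C([0,\infty);H^m)\cap C^1([0,\infty);H^{m-1}).
\]
For data in $C^\infty(\R^3)$, with no condition at infinity, it has a unique
global $C^\infty$ solution.
\end{thm}

By uniqueness, smooth data independent of $x_3$ give solutions independent of
$x_3$. The theorem therefore also covers two space dimensions, for every
polarization. Combined with \cite[Theorem~1.1]{He}, it shows that the sign in
\eqref{eq:He} decides whether smooth solutions can blow up.

The proof, given in the appendix, consists in showing that the filtered field
$Y$ is the electric field of a system of the form \eqref{eq:system}.

\section{Proof of Theorem~\ref{thm:weighted} and Morrey estimates for the
charge}\label{sec:weighted}

For vector fields $u$ and $v$, set
\[
\N(u,v)=\dv u\,\dv v-\partial_iu_j\,\partial_jv_i,
\]
with summation over repeated indices. This form is symmetric, and
$\int_B\N(u,v)\,dx=0$ if $u\in H^1_0(B)$ and $v\in H^1(B)$. Hence
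$\int_B\N(v,v)\,dx$ depends only on the trace of $v$ on $\partial B$. We first
bound $\N$ from below in the presence of a weight.

\begin{lem}\label{lem:null}
Let $0<\alpha<3$ and $v\in C^1_c(\R^3;\R^3)$. Then
\[
\int_{\R^3}\frac{\N(v,v)}{|x|^\alpha}\,dx\ge
-\frac\alpha2\int_{\R^3}\frac{|\nabla v|^2}{|x|^\alpha}\,dx .
\]
\end{lem}

\begin{proof}
Let $B_R=B(0,R)$. Expand $v=\sum_{l\ge0}v_l$ on $\partial B_1$ in spherical
harmonics, component by component, and let $\tilde v$ be its harmonic
extension to $B_1$. We have $\N(\tilde v,\tilde v)\ge-|\nabla\tilde v|^2$.
Also $l\le l(l+1)/2$ for every integer $l\ge0$. Therefore
\[
\int_{B_1}\N(v,v)=\int_{B_1}\N(\tilde v,\tilde v)
\ge-\sum_ll\,\|v_l\|_{L^2(\partial B_1)}^2
\ge-\frac12\int_{\partial B_1}|\nabla v|^2 .
\]
By scaling, $\int_{B_R}\N(v,v)\ge-\frac R2\int_{\partial B_R}|\nabla v|^2$ for
every $R>0$. Multiply by $\alpha R^{-\alpha-1}$ and integrate in $R$.
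\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By Hardy's inequality and the embedding $H^2\subset L^\infty$, all three
integrals are continuous on $H^2$. We may thus assume that $E\in C_c^\infty$.
Set
\[
v=|E|E\in C^1_c,\qquad A_{ij}=\partial_iE_j,\qquad\rho=\tr A,\qquad b=AE .
\]
Where $E\ne0$, we have
\[
\partial_ig_j=|E|^2A_{ij}+2b_iE_j,\qquad
\partial_iv_j=|E|A_{ij}+\frac{b_iE_j}{|E|},
\]
and both gradients vanish where $E=0$. Direct substitution gives
\begin{gather}
\N(E,g)=|E|^2(\rho^2-\tr A^2)+2\rho\,b\cdot E-2b\cdot A^TE=\N(v,v),
\label{eq:key}\\
\partial_iE_j\,\partial_ig_j=|E|^2|A|^2+2|b|^2,\qquad
|\nabla v|^2=|E|^2|A|^2+3|b|^2 .\label{eq:grads}
\end{gather}
By \eqref{eq:key},
\[
\dv E\,\dv g=\N(v,v)+\partial_iE_j\,\partial_ig_j
+(\partial_iE_j-\partial_jE_i)\,\partial_jg_i .
\]
The absolute value of the last term is at most
\[
3\sqrt2\,|E|^2|A|\,|\curl E|\le\tfrac16|E|^2|A|^2+27|E|^2|\curl E|^2 .
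\]
Since $\alpha\le4/3$, \eqref{eq:grads} gives
\[
\partial_iE_j\,\partial_ig_j-\frac\alpha2|\nabla v|^2
=\Bigl(1-\frac\alpha2\Bigr)|E|^2|A|^2+\Bigl(2-\frac{3\alpha}2\Bigr)|b|^2
\ge\frac13|E|^2|A|^2 .
\]
Integrate against $|x|^{-\alpha}$ and apply Lemma~\ref{lem:null}.
\end{proof}

It remains to prove the pointwise bound for $E^\parallel$.

\begin{proof}[Proof of Proposition~\ref{prop:par}]
Let $\alpha=1+\sigma/2\le9/8$, $x_0\in\R^3$ and $w(x)=|x-x_0|^{-\alpha}$. The
vector $\varrho=(\dv U_1,\dots,\dv U_n)$ solves
\[
\partial_t\varrho=\ell\varrho-(\dv g,0,\dots,0),
\]
so $\varrho\in C^1([0,T);H^1)$. By Hardy's inequality,
$\int w|\varrho|^2\le C\|\varrho\|_{H^1}^2$ uniformly in $x_0$.
Theorem~\ref{thm:weighted}, translated to $x_0$, gives
\[
\frac12\frac{d}{dt}\int w|\varrho|^2\,dx\le C\int w|\varrho|^2\,dx
+27\int w|E|^2|\curl E|^2\,dx .
\]
Since $2\alpha<2+2\sigma$, the function $w^2$ belongs to
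$L^{3/(2+2\sigma)}(B(x_0,1))$, and $w\le1$ outside this ball. By H\"older's
inequality,
\[
\int w^2|E|^4\,dx\le C\|E\|_{12/(1-2\sigma)}^4+\|E\|_4^4 .
\]
The Cauchy--Schwarz inequality and \eqref{eq:b2} then give
\[
\int_0^{t_1}\!\!\int w|E|^2|\curl E|^2\,dx\,dt\le CX^{1/2}.
\]
By Gronwall's lemma, we obtain the Morrey type estimate
\[
\sup_{t\le t_1}\ \sup_{x_0\in\R^3}\int\frac{|\dv E(t,x)|^2}{|x-x_0|^\alpha}\,dx
\le C(1+X^{1/2}).
\]
As $\alpha>1$, the function $|x|^{\alpha-4}$ is integrable on the unit ball.
Hence
\[
|E^\parallel(t,x_0)|\le\frac1{4\pi}\int\frac{|\dv E|}{|x-x_0|^2}\,dx
\le C\Bigl(\int w|\dv E|^2\,dx\Bigr)^{1/2}+C\|\dv E\|_2 ,
\]
and the right-hand side is at most $C(1+X)^{1/4}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} G.~S. Alberti and Y.~Capdeboscq, Elliptic regularity theory
applied to time harmonic anisotropic Maxwell's equations with less than
Lipschitz complex coefficients, \emph{SIAM J. Math. Anal.} 46 (2014).

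\bibitem{BS} C.~Bresch and R.~Schnaubelt, Local wellposedness of Maxwell
systems with retarded material laws in low regularity.

\bibitem{CK} M.~Christ and A.~Kiselev, Maximal functions associated to
filtrations, \emph{J. Funct. Anal.} 179 (2001).

\bibitem{Cor} H.~O. Cordes, \"Uber die erste Randwertaufgabe bei quasilinearen
Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen,
\emph{Math. Ann.} 131 (1956).

\bibitem{DIW} T.~Dohnal, M.~Ionescu-Tira and M.~Waurick, Well-posedness and
exponential stability of nonlinear Maxwell equations for dispersive materials
with interface, \emph{J. Differential Equations} 383 (2024).

\bibitem{GV} J.~Ginibre and G.~Velo, Generalized Strichartz inequalities for
the wave equation, \emph{J. Funct. Anal.} 133 (1995).

\bibitem{GN} J.~A. Griepentrog and J.~Naumann, Well-posedness of the Maxwell
equations with nonlinear Ohm law, arXiv:2208.03019.

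\bibitem{HS} A.~Haarala and S.~Sarsa, Global second order Sobolev-regularity
of $p$-harmonic functions, arXiv:2204.13550.

\bibitem{He} R.~He, Finite-time blowup for Maxwell's equations with active
retarded material laws, arXiv:2612.22480.

\bibitem{Hor} L.~Hornung, Strong solutions to a nonlinear stochastic Maxwell
equation with a retarded material law, \emph{J. Evol. Equ.} 18 (2018).

\bibitem{JMR} J.-L. Joly, G.~M\'etivier and J.~Rauch, Global solutions to
Maxwell equations in a ferromagnetic medium, \emph{Ann. Henri Poincar\'e} 1
(2000).

\bibitem{Kos} A.~Koshelev, \emph{Regularity Problem for Quasilinear Elliptic
and Parabolic Systems}, Lecture Notes in Math. 1614, Springer, 1995.

\bibitem{LPS} I.~Lasiecka, M.~Pokojovy and R.~Schnaubelt, Exponential decay of
quasilinear Maxwell equations with interior conductivity, \emph{Nonlinear
Differential Equations Appl.} 26 (2019).

\bibitem{LS} J.-L. Lions and W.~A. Strauss, Some non-linear evolution
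equations, \emph{Bull. Soc. Math. France} 93 (1965).

\bibitem{LV} P.-L. Lions and C.~Villani, R\'egularit\'e optimale de racines
carr\'ees, \emph{C. R. Acad. Sci. Paris S\'er. I} 321 (1995).

\bibitem{RS} I.~Rodnianski and W.~Schlag, Time decay for solutions of
Schr\"odinger equations with rough and time-dependent potentials,
\emph{Invent. Math.} 155 (2004).

\bibitem{TUY} G.~Todorova, D.~U\u{g}urlu and B.~Yordanov, Regularity and
scattering for the wave equation with a critical nonlinear damping,
\emph{J. Math. Soc. Japan} 61 (2009).

\bibitem{WY} K.~Wakasa and B.~Yordanov, Global regularity for supercritical
nonlinear dissipative wave equations in 3D, arXiv:1606.06886.

\bibitem{Yin99} H.-M. Yin, On a singular limit problem for nonlinear Maxwell's
equations, \emph{J. Differential Equations} 156 (1999).

\bibitem{Yin04} H.-M. Yin, Regularity of weak solution to Maxwell's equations
and applications to microwave heating, \emph{J. Differential Equations} 200
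(2004).

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:retarded}}

\emph{Step 1. Local theory.} Let $\Psi=(\Psi_1,\dots,\Psi_d)$ be the fields
determined by $\partial_t\Psi=A\Psi+b\cE$ and $\Psi(0)=0$, where
$b\cE=(b_1\cE,\dots,b_d\cE)$. The linear memory term in \eqref{eq:ret2} is
then $c\cdot\Psi=\sum_jc_j\Psi_j$. Problem \eqref{eq:ret1}--\eqref{eq:ret2} is
equivalent to the semilinear system
\begin{equation}\label{eq:aug}
\left\{\begin{aligned}
\partial_t\cE&=\curl\cH-c\cdot(A\Psi+b\cE)-\kappa\gamma\,Dg(Y)(\cE-Y),\\
\partial_t\cH&=-\curl\cE,\qquad\partial_tY=\gamma(\cE-Y),\qquad
\partial_t\Psi=A\Psi+b\cE,
\end{aligned}\right.
\end{equation}
with data $(\cE_0,\cH_0,0,0)$. As in Lemma~\ref{lem:local}, it has a unique
maximal solution in $C([0,T);H^m)$, and if $T<\infty$ then $(\cE,Y)$ is
unbounded in $L^\infty$. Suppose that $T<\infty$.

\emph{Step 2. Reduction to \eqref{eq:system}.} Set
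\[
h=\gamma\int_0^t\cH\,d\tau,\qquad\eta=\gamma\cH+\curl Y-\gamma h,\qquad
\Theta=\Psi-\gamma^{-1}bY .
\]
By \eqref{eq:ret1}, $\gamma\cD=\gamma\cE_0+\curl h$. Using this,
$\cE=\cD-c\cdot\Psi-\kappa g(Y)$ and \eqref{eq:aug}, we find
\begin{align*}
\partial_tY&=\curl h-\gamma\kappa\,g(Y)-(\gamma+c\cdot b)Y+\gamma\cE_0
-\gamma\,c\cdot\Theta,\\
\partial_th&=-\curl Y+\gamma h+\eta,\\
\partial_t\eta&=-\gamma^2h-\gamma\eta,\\
\partial_t\Theta&=A\Theta+(\gamma^{-1}Ab+b)Y .
\end{align*}
We regard $\cE_0$ as one more unknown, with zero time derivative. Then
$U=\sqrt{\gamma\kappa}\,(Y,h,\eta,\cE_0,\Theta)$ solves a system of the form
\eqref{eq:system}. The fields $Y$, $h$ and $\Theta$ belong to $C([0,T);H^2)$.
So does $\eta$, by its equation and because $\eta(0)=\gamma\cH_0$. By
uniqueness, $U$ is the restriction of the global $H^2$ solution given by
Theorem~\ref{thm:main}. In particular, $Y$ is bounded in $H^2$ on $[0,T)$.

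\emph{Step 3. Conclusion.} Since $H^2$ is an algebra, we now have
\[
\|Dg(Y)(\cE-Y)\|_{H^2}\le C(1+\|\cE\|_{H^2}).
\]
Gronwall's lemma applied to \eqref{eq:aug} bounds $\cE$ in
$H^2\subset L^\infty$ on $[0,T)$. This contradicts Step~1, so $T=\infty$. The
statement for smooth data follows from finite speed of propagation for
\eqref{eq:aug}, as in the proof of Theorem~\ref{thm:main}. \qed

\end{document}
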